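# Sums of norms have linear-size sparsifiers; sums of their higher powers do not

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sum of seminorms on $\mathbb R^n$ is approximated within $1\pm\varepsilon$ by a weighted sum of at most $\lceil 10n/\varepsilon^2\rceil$ of its terms. Consequently, every $n$-vertex hypergraph has a cut sparsifier with $O(n/\varepsilon^2)$ hyperedges, which is optimal. For every $p>1$, we construct sums of $p$-th powers of norms whose sparsifiers need $\Omega(n^{(p+1)/2})$ terms. This answers a question of Jambulapati, Lee, Liu and Sidford in the negative. The exponent $(p+1)/2$ is sharp for all $p\ge2$.

## 1. Introduction

Let $N_1,\dots,N_m$ be seminorms on $\mathbb R^n$, let $p\ge1$, and let $0<\varepsilon<1$. An *$\varepsilon$-sparsifier* of $F=\sum_iN_i^p$ is a choice of weights $w_i\ge0$ such that
$$(1-\varepsilon)F(x)\le\sum_iw_iN_i(x)^p\le(1+\varepsilon)F(x)\qquad\text{for all }x\in\mathbb R^n.$$
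Its size is the number of nonzero weights. Let $s_p(n,\varepsilon)$ be the smallest size that suffices for every finite family.

### Previous results

Suppose first that each $N_i$ is the absolute value of a linear functional. Then size $O(n/\varepsilon^2)$ suffices for $p=2$ by Batson, Spielman and Srivastava [3], and for $p=1$ by Reis and Rothvoss [11]. Dai and Kosov obtained size linear in $n$ for the intermediate exponents; see [6].

For arbitrary seminorms, the best bounds we know are those of Jambulapati, Lee, Liu and Sidford [7]. They proved
$$s_1(n,\varepsilon)=O\big(\varepsilon^{-2}n\log(n/\varepsilon)(\log n)^{5/2}\big).$$
For $1<p\le2$ they obtained nearly linear size when $F^{1/p}$ is $p$-uniformly smooth, and size $\widetilde O(n^{2-1/p}/\varepsilon^2)$ in general. They asked whether the smoothness hypothesis can be dropped.

A central special case is hypergraph cut sparsification, studied by Kogan and Krauthgamer [8]. For unrestricted rank, the best known bound is $O(n\log n/\varepsilon^2)$ hyperedges, due to Chen, Khanna and Nagda [5]. Liu and Zhang [10] recently extended that bound to spectral sparsifiers. Whether the logarithm is needed for cuts has remained open.

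### New results

**Theorem 1.** Let $K_1,\dots,K_m\subset\mathbb R^n$ be nonempty compact convex sets, let $K=K_1+\dots+K_m$, and let $0<\varepsilon<1$. There are weights $w_i\ge0$, at most $\lceil10n/\varepsilon^2\rceil$ of them nonzero, and vectors $y,z$ such that
$$y+(1-\varepsilon)K\subseteq\sum_iw_iK_i\subseteq z+(1+\varepsilon)K.$$
If every $K_i$ is origin-symmetric, one can take $y=z=0$. In particular,
$$s_1(n,\varepsilon)\le\lceil10n/\varepsilon^2\rceil.$$

The last assertion follows because seminorms are exactly the support functions of origin-symmetric compact convex sets.

**Corollary 2.** Let $|V|=n$ and $0<\varepsilon<1$.

1. Every nonnegatively weighted hypergraph on $V$ has a reweighted subhypergraph with at most $\lceil10n/\varepsilon^2\rceil$ hyperedges that preserves every cut within $1\pm\varepsilon$.
2. Let $f_1,\dots,f_m:2^V\to\mathbb R_{\ge0}$ be submodular with $f_i(\varnothing)=0$, each either symmetric or monotone. A weighted sum of at most $\lceil10n/\varepsilon^2\rceil$ of them approximates $\sum_if_i$ within $1\pm\varepsilon$ on every subset of $V$.

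The order $n/\varepsilon^2$ is optimal in both results for $\varepsilon>n^{-1/2}$, since it is already necessary for graph cuts [2].

**Theorem 3.** Let $p>1$, $D\ge1$ and $n\ge n_0(p,D)$. There are norms $N_1,\dots,N_m$ on $\mathbb R^n$ such that any nonnegative weights satisfying
$$\sum_iN_i^p\le\sum_iw_iN_i^p\le D\sum_iN_i^p\tag{1}$$
have at least $c_pD^{-1-2/p}\,n^{(p+1)/2}$ nonzero entries.

So the smoothness hypothesis of [7] cannot be dropped. Among exponents $p\ge1$, only $p=1$ admits linear or nearly linear sparsifiers for arbitrary norms.

**Theorem 4.** For $p\ge2$,
$$s_p(n,\varepsilon)\le C_p\,\varepsilon^{-2}n^{(p+1)/2}\log(2n/\varepsilon).$$

Theorems 3 and 4 determine the exponent of $n$ for every $p\ge2$. For sums of squared norms it is $3/2$.

### Method and credit

Our argument has a parallel in Brazitikos's proof of a quantitative Helly theorem [4]. He passes to the dual side, where John's theorem gives a decomposition with weights summing to $n$. He then thins it to $O(n)$ terms using the barrier method of [3], and reads off a containment of convex bodies. Passing through an ellipsoid costs a factor of at least $\sqrt n$ in that argument.

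We also use a barrier method, but work directly with the dual decomposition $K=\sum_iK_i$. Volume replaces the determinant, and normalized mixed volumes, again summing to $n$, replace John's weights.

The use of volumes of Minkowski differences in sparsification is due to Reis and Rothvoss [11], who combined them, for segments, with hypercontractivity and partial colouring. Here they serve as barriers in a deterministic greedy argument. Optimizing over the position of the barrier follows the regularization viewpoint of Allen-Zhu, Liao and Orecchia [1]. The proof of Theorem 4 adapts the sampling and covering method of [7].

## 2. Proof of Theorem 1

Write $|L|$ for volume, $h_L$ for the support function, and
$$L\ominus C=\{x:x+C\subseteq L\}.$$
For a convex body $L$ and a compact convex set $C\ni0$, let
$$S(L,C)=nV(L,\dots,L,C),$$
where $V$ is mixed volume. We use these standard facts [12, Chapter 5]:

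- $S(L,C)$ is nonnegative, continuous, and Minkowski linear in $C$.
- For $t\ge0$, the volume $|L+tC|$ is a polynomial in $t$ with nonnegative coefficients, beginning $|L|+tS(L,C)$.
- If $P$ is a polytope with facets $E$ and outer unit normals $\nu_E$, then $S(P,C)=\sum_E\operatorname{vol}_{n-1}(E)\,h_C(\nu_E)$.

The following inequalities are classical. We include the short proof.

**Lemma 5.** For $t\ge0$,
$$|L+tC|\ge|L|+tS(L,C),\qquad |L\ominus tC|\ge|L|-tS(L,C).$$

*Proof.* The first inequality follows from the polynomial expansion. For the second, rescale $C$ so that $t=1$, and first let $L=P$ be a polytope. For each facet $E$, fix $c_E\in C$ with $\langle c_E,\nu_E\rangle=h_C(\nu_E)$.

Take $x\in P\setminus(P\ominus C)$, and let $r\in[0,1)$ be maximal with $x+rC\subseteq P$. By maximality, some facet $E$ satisfies
$$\langle x,\nu_E\rangle+r\,h_C(\nu_E)=h_P(\nu_E).$$
The point $x+rc_E$ lies in $P$ and on the hyperplane of $E$, so it lies in $E$. Thus the prisms $E-[0,1]c_E$ cover $P\setminus(P\ominus C)$. Their volumes sum to $S(P,C)$.

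For general $L$, take polytopes $P\subseteq L$ converging to $L$. Then $|L\ominus C|\ge|P\ominus C|\ge|P|-S(P,C)$, and we pass to the limit. ∎

### The potential

Translate each $K_i$ so that $0$ is in its relative interior. No translation is needed in the symmetric case. Restricting to the span of $K$, and ignoring the trivial case $K=\{0\}$, we may assume $0\in\operatorname{int}K$. Normalize volume so that $|K|=1$.

Put $h_i=h_{K_i}$ and $h=h_K=\sum_ih_i$, so that $0\le h_i\le h$. For any real linear combination $G$ of the $h_i$, define
$$W(G)=\{y:\langle y,x\rangle\le G(x)\text{ for all }x\}.$$
This set is compact and convex, possibly empty. A nonempty compact convex set $L$ lies in $W(G)$ exactly when $h_L\le G$. Define
$$\Phi(G)=\sup_{s\in\mathbb R}\big(\log|W(G+sh)|-ns\big).\tag{2}$$
In particular, $\Phi(0)=\max_{s>0}(n\log s-ns)=-n$.

**Lemma 6.** The supremum in (2) is finite and attained. Moreover, there are numbers $d_i(G)\ge0$ with $\sum_id_i(G)=n$ such that
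$$\Phi(G+th_i)\ge\Phi(G)+\log\big(1+t\,d_i(G)\big)\tag{3}$$
for every $i$ and every real $t$ with $1+t\,d_i(G)>0$.

*Proof.* Choose $c$ with $|G|\le ch$, and put $v(s)=|W(G+sh)|$. The function $v$ is nondecreasing. It is right-continuous because
$$W(G+sh)=\bigcap_{s'>s}W(G+s'h).$$
Hence it is upper semicontinuous. It vanishes for $s\le-c$, is positive for $s>c$, and satisfies $v(s)\le(s+c)^n$ for $s\ge-c$. So $v(s)e^{-ns}$ attains a positive maximum.

Fix a maximizer $s$, and let $L=W(G+sh)$, which is a convex body. Let $C\ni0$ be compact and convex. The set $W(G+sh+th_C)$ contains $L+tC$ when $t\ge0$, and contains $L\ominus|t|C$ when $t<0$. By Lemma 5,
$$|W(G+sh+th_C)|\ge|L|+tS(L,C)\qquad(t\in\mathbb R).\tag{4}$$

Set $d_i(G)=S(L,K_i)/|L|$. Taking $C=K_i$ in (4) proves (3).

By linearity, $\delta:=\sum_id_i(G)$ equals $S(L,K)/|L|$. Taking $C=K$ in (4) and using the maximality of $s$ gives
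$$1+t\delta\le v(s+t)/v(s)\le e^{nt}\qquad(t\in\mathbb R).$$
Letting $t\to0$ from both sides gives $\delta=n$. ∎

### The greedy construction

Set
$$T=\lceil10n/\varepsilon^2\rceil,\qquad \kappa=T/n\ge10,\qquad \eta=\kappa^{-1/2}.$$
Start with $A=0$ and repeat the following step $T$ times.

The numbers $d_i(A)$ and $d_i(-A)$ are nonnegative, and both families sum to $n$. So some index $i$ satisfies
$$d_i(A)>0\quad\text{and}\quad d_i(-A)\le d_i(A).$$
Replace $A$ by $A+th_i$, where $t=\eta/d_i(A)$.

Since $t\,d_i(A)=\eta$ and $t\,d_i(-A)\le\eta<1$, inequality (3) gives
$$\Phi(A+th_i)\ge\Phi(A)+\log(1+\eta),\qquad \Phi(-A-th_i)\ge\Phi(-A)+\log(1-\eta).$$
After $T$ steps, $A$ is a nonnegative combination of at most $T$ of the $h_i$, and
$$\Phi(\pm A)\ge-n+T\log(1\pm\eta).\tag{5}$$

### Reading off the containment

Let the suprema defining $\Phi(A)$ and $\Phi(-A)$ be attained at $s=-\ell$ and $s=u$, respectively. Put
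$$L_-=W(A-\ell h),\quad L_+=W(uh-A),\quad r_\pm=|L_\pm|^{1/n}>0,\quad g=u-\ell.$$
Dividing (5) by $n$ gives
$$\log r_-+\ell\ge-1+\kappa\log(1+\eta),\qquad \log r_+-u\ge-1+\kappa\log(1-\eta).\tag{6}$$

We have $h_{L_-}+h_{L_+}\le gh$. Since $L_-+L_+$ has interior points, $g>0$ and $L_-+L_+\subseteq gK$. The Brunn–Minkowski inequality gives $r_-+r_+\le g$, so $r_-r_+\le(g/2)^2$. Adding the inequalities in (6),
$$g-2\log(g/2)\le2-\kappa\log(1-1/\kappa)\le2+\frac{\kappa}{\kappa-1}<3.12.$$
The left side is increasing for $g\ge2$ and exceeds $3.16$ at $g=5$. Hence $g<5$, and so $r_-<5$.

Using $\log(1+\eta)\ge\eta-\eta^2/2$ in (6),
$$\ell\ge\sqrt\kappa-\tfrac32-\log5\ge\sqrt\kappa-3.11>0.$$
Since $2\sqrt\kappa\ge6.32/\varepsilon$, it follows that
$$\frac{u-\ell}{u+\ell}=\frac{g}{2\ell+g}\le\frac5{2\sqrt\kappa-1.22}\le\varepsilon.\tag{7}$$

Choose $y_\pm\in L_\pm$. By the definition of these sets,
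$$\ell h(x)+\langle y_-,x\rangle\le A(x)\le uh(x)-\langle y_+,x\rangle\qquad\text{for all }x.$$
Multiplying by $2/(u+\ell)$ and using (7) gives the required containments. If the $K_i$ are origin-symmetric, so are $L_\pm$, and we take $y_\pm=0$. ∎

### Proof of Corollary 2

For a hyperedge $e$ of weight $c_e$, use the seminorm
$$N_e(x)=c_e\max_{u,v\in e}|x_u-x_v|.$$
Then $N_e(\mathbf 1_S)$ equals $c_e$ if $S$ cuts $e$, and equals $0$ otherwise.

For a submodular $f$ with $f(\varnothing)=0$, the Lovász extension $\hat f$ is convex and positively homogeneous, and $\hat f(\mathbf 1_S)=f(S)$. If $f$ is symmetric, then $\hat f$ is even and hence a seminorm. If $f$ is monotone, then $\hat f$ is coordinatewise nondecreasing, so $x\mapsto\hat f(|x_1|,\dots,|x_n|)$ is a seminorm.

In each case, apply Theorem 1 and evaluate at indicator vectors. ∎

## 3. Proof of Theorem 3

We place about $\sqrt n$ norms on each of about $n^{p/2}$ nearly disjoint blocks of coordinates. A test vector supported on one block will be able to single out any subset of that block's norms.

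Choose a prime $q$ with $\sqrt n/2\le q\le\sqrt n$, and label $q^2$ of the coordinates by $\mathbb F_q^2$. Put
$$\gamma=(10D)^{-1/p},\qquad r=\lceil p\rceil-1,\qquad k=\lfloor\gamma^2q/3\rfloor,\qquad M=\lfloor(\gamma q/r)^p\rfloor.$$
For $n\ge n_0(p,D)$ we have $k,M\ge1$ and $1/q\le\gamma$.

**Blocks.** Since $M\le q^{r+1}$, we can choose $M$ distinct polynomials over $\mathbb F_q$ of degree at most $r$. Call their graphs *blocks*. This is the familiar design used by Nisan and Wigderson. Each block has $q$ points, and two blocks share at most $r$ points. For a block $B$, let $x_B\in\mathbb R^q$ be the restriction of $x$ to $B$, indexed by the first coordinate.

**A code.** There are vectors $a_J\in\{-1,1\}^q$, one for each $J\subseteq[k]$, such that
$$|\langle a_J,a_{J'}\rangle|\le\gamma q\qquad(J\ne J').$$
Indeed, choose them independently and uniformly. By Hoeffding's inequality and a union bound, the probability of failure is at most $4^ke^{-\gamma^2q/2}<1$.

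**The norms.** For each block $B$ and each $i\in[k]$, define
$$N_{B,i}(x)=\frac1q\max\Big\{\|x\|_\infty,\ \max_{J\ni i}|\langle a_J,x_B\rangle|\Big\}.$$
Let $x^{B,J}$ equal $a_J$ on $B$ and zero elsewhere. Then
$$\begin{aligned}
N_{B,i}(x^{B,J})&=1&&\text{if }i\in J,\\
N_{B,i}(x^{B,J})&\le\gamma&&\text{if }i\notin J,\\
N_{B',i}(x^{B,J})&\le r/q&&\text{if }B'\ne B.
\end{aligned}\tag{8}$$
Also, $M(r/q)^p\le\gamma^p\le1$.

Suppose weights $w_{B,i}$ satisfy (1). Evaluating the upper inequality at $x^{B,[k]}$ gives, for every block $B$,
$$\sum_iw_{B,i}\le D\big(k+Mk(r/q)^p\big)\le2Dk.\tag{9}$$

Now fix $B$ and let $J=\{i:w_{B,i}=0\}$. Evaluate the lower inequality of (1) at $x^{B,J}$. By (8) and (9),
$$|J|\le\sum_{B',i}w_{B',i}N_{B',i}(x^{B,J})^p\le2Dk\big(\gamma^p+M(r/q)^p\big)\le4Dk\gamma^p=\frac{2k}5.$$
Every block therefore retains at least $3k/5$ of its norms. The number of nonzero weights is at least
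$$\tfrac35Mk\ge c'_p\,\gamma^{p+2}q^{p+1}\ge c_pD^{-1-2/p}n^{(p+1)/2}.\qquad∎$$

## 4. Proof of Theorem 4

Discard zero seminorms and pass to a quotient, so that $N=F^{1/p}$ is a norm. Let $\mathcal B$ be its unit ball. The constant $C_p$ may change from line to line.

**Step 1: sensitivities.** Put $\sigma_i=\max_{\mathcal B}N_i^p$. We claim that
$$\sum_i\sigma_i\le n^{p/2}.\tag{10}$$
Choose a maximizer $x_i\in\mathcal B$ and a linear functional $a_i$ with $|a_i(\cdot)|\le N_i$ and $a_i(x_i)=N_i(x_i)$. Then $\sum_j|a_j(x_i)|^p\le1$.

Work modulo the common kernel of the $a_j$, in dimension $d\le n$. Lewis's theorem [9], the $L_p$ form of John's decomposition, gives a Euclidean structure in which
$$\sum_j\|a_j\|_2^{p-2}\,a_j\otimes a_j=I_d.$$
Taking traces gives $\sum_j\|a_j\|_2^p=d$. By Hölder's inequality,
$$\|x_i\|_2^2=\sum_j\|a_j\|_2^{p-2}a_j(x_i)^2\le d^{1-2/p}.$$
Hence $\sigma_i\le\|a_i\|_2^p\,d^{p/2-1}$, and summing proves (10).

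**Step 2: sampling.** Let $Z$ have density proportional to $e^{-N(z)}$. Then $N(Z)$ has the Gamma distribution of shape $n$, so $\mathbb E N(Z)^p\le(n+p)^p$. Draw $s\ge2$ independent indices $i_1,\dots,i_s$ with probabilities
$$\pi_i=\frac12\left(\frac{\sigma_i}{\sum_j\sigma_j}+\frac{\mathbb EN_i(Z)^p}{\mathbb EN(Z)^p}\right).$$
Set $M_j=\pi_{i_j}^{-1/p}N_{i_j}$. For fixed $x$, the variable $M_j(x)^p$ has mean $F(x)$. For every outcome of the sampling,
$$\max_{\mathcal B}M_j\le R:=2\sqrt n,\qquad \mathbb E_ZM_j(Z)\le2(n+p).$$

**Step 3: covering.** Fix the sample and put $\|x\|_*=\max_jM_j(x)$. Borell's lemma states that a seminorm $M$ of a log-concave random vector satisfies $\mathbb P\{M(Z)>Ct\,\mathbb EM(Z)\}\le2e^{-t}$ for $t\ge0$. A union bound gives
$$\mathbb P\{\|Z\|_*\le\rho\}\ge\tfrac12,\qquad\text{where }\rho=C_p\,n\log s\ge R.$$

Suppose $x_1,\dots,x_Q\in\mathcal B$ have pairwise $\|\cdot\|_*$-distances greater than $t$. The sets
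$$(2\rho/t)x_a+\{z:\|z\|_*\le\rho\},\qquad a=1,\dots,Q,$$
are disjoint. By the triangle inequality for $N$, each has probability at least $\frac12e^{-2\rho/t}$. Hence the covering numbers of $\mathcal B$ satisfy
$$\log\mathcal N(\mathcal B,\|\cdot\|_*,t)\le\log2+2\rho/t.\tag{11}$$

**Step 4: chaining.** Let $Y=\sup_{\mathcal B}s^{-1}\sum_jM_j^p$. For $x,y\in\mathcal B$, the mean value theorem and $p\ge2$ give
$$\sum_j\big(M_j(x)^p-M_j(y)^p\big)^2\le2p^2R^{p-2}sY\,\|x-y\|_*^2.$$
For independent random signs $\xi_j$, Dudley's entropy bound and (11) yield
$$\mathbb E_\xi\sup_{\mathcal B}\Big|\sum_j\xi_jM_j^p\Big|\le C_p\sqrt{R^{p-2}sY}\int_0^{2R}\sqrt{\log2+2\rho/t}\,dt\le C_p\sqrt{R^{p-1}\rho\,sY}.$$

Let $\Delta=\mathbb E\sup_{\mathcal B}|s^{-1}\sum_jM_j^p-F|$, which is finite. Since $\mathbb EY\le1+\Delta$, symmetrization and Jensen's inequality give
$$\Delta\le\alpha\sqrt{1+\Delta},\qquad \alpha=C_p\sqrt{\frac{n^{(p+1)/2}\log s}{s}}.$$
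For $s$ of the size stated in Theorem 4, we have $\alpha\le\varepsilon/2$, and hence $\Delta\le\varepsilon$. Some sample therefore has error at most $\varepsilon$ on $\mathcal B$. By homogeneity it is an $\varepsilon$-sparsifier. ∎

## 5. What remains open

For $1<p<2$, the optimal exponent of $n$ lies between $(p+1)/2$ and $2-1/p$; we do not determine it. We do not decide whether *spectral* hypergraph sparsifiers can have linear size. Theorem 3 shows that a proof would have to use more than the fact that hyperedge energies are squared seminorms. Finally, the construction in Theorem 1 uses exact mixed volumes, and we make no claim about its running time.
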